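\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathbf W}
\newcommand{\bO}{\mathbf O}
\newcommand{\D}{\Delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DHm}{DH}

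\begin{document}

\title{Stable Degenerations and the Decidability of K-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that K-semistability and K-polystability of log Fano pairs and log Fano cones are decidable. Hence so is the existence of K\"ahler-Einstein metrics and of Ricci-flat K\"ahler cone metrics on them. We give an algorithm that computes exactly the local volume, the minimizing valuation and the two-step degeneration of a klt singularity. For an arbitrary log Fano fibration germ, the weighted volume is computable to any precision, and the two-step degeneration is computable if Schanuel's conjecture holds. The main ingredient is a finite criterion: a polarized log Fano fibration germ is K-polystable if and only if all members of a single finite type family of boundaries are log canonical.
\end{abstract}

\maketitle
\tableofcontents

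The ground field $k$ is algebraically closed of characteristic $0$. In statements about algorithms, $k$ is the algebraic closure of a finitely generated field, such as $\overline\Q$, and varieties are given by equations.

\section{Introduction}

By the Yau-Tian-Donaldson correspondence, a Fano variety carries a K\"ahler-Einstein metric exactly when it is K-polystable \cite{CDS15,Tia15,Li22,LXZ22}. There are parallel theorems for Ricci-flat K\"ahler cones \cite{CS19,Li21} and for compact K\"ahler-Ricci solitons \cite{HL23,BLXZ23}. One purpose of these theorems is to replace a differential equation by a condition that can be checked. But K-polystability is an inequality for all valuations, and it is not clear that it can be checked in finitely many steps. In practice it is verified one family at a time, as in \cite{AZ22,ACC23}.

The same problem arises for unstable objects. Every klt singularity has a canonical two-step degeneration, obtained by minimizing the normalized volume \cite{Li18,LX18,LWX21,XZ25}. Every log Fano pair has one as well \cite{BLXZ23}. Sun and Zhang \cite{SZ24} placed both cases in the setting of \emph{log Fano fibration germs} $(X,\D)\to Z\ni o$ and introduced the weighted volume $\W$. Han, Miao, Qi, Wang and Zhang \cite{HMQWZ26} then proved that $\W$ has a unique minimizer $v_0$, and that $v_0$ induces a K-semistable degeneration, followed by a K-polystable one. The proofs use compactness and boundedness, and they do not say how to find $v_0$. It is easy to show that a valuation is not the minimizer, by exhibiting a better one. The difficulty is to certify that no better one exists.

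In this paper we construct such certificates, and obtain the following theorem.

\begin{thm}\label{thm:main}
There are algorithms that perform the following tasks in all dimensions.
\begin{enumerate}
\item {\rm (Weighted volumes).} Given a log Fano fibration germ, compute $\W(X,\D)$ to any prescribed precision.
\item {\rm (Singularities).} Given a klt singularity, compute exactly its local volume, the minimizer of the normalized volume, its K-semistable degeneration, and a K-polystable degeneration of the latter.
\item {\rm (Fibration germs).} Given a log Fano fibration germ and an oracle for the first order theory of $(\R,+,\cdot,\exp)$, compute $v_0$, its K-semistable degeneration, and a K-polystable degeneration of the latter.
\end{enumerate}
\end{thm}

Here K-polystability is taken equivariantly for a maximal torus. For log Fano pairs and cones this agrees with the usual notion \cite{LWX21}. Parts (1) and (2) are unconditional. The oracle in (3) exists if Schanuel's conjecture holds \cite{MW96}. It is used only to decide whether a soliton vector lies in a given rational cone, and we do not know how to remove it. We prove no bound on running times.

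\begin{cor}\label{cor:main}
\begin{enumerate}
\item K-semistability and K-polystability are decidable for log Fano pairs, and for log Fano cones with algebraic Reeb vector. In particular, it is decidable whether a Fano variety over $\overline\Q$ admits a K\"ahler-Einstein metric, and whether such a cone admits a Ricci-flat K\"ahler cone metric with the given Reeb vector.
\item In a $\Q$-Gorenstein family of log Fano pairs, the K-semistable locus and the K-polystable locus are computable.
\item If Schanuel's conjecture holds, it is decidable whether a Fano variety over $\overline\Q$ admits a K\"ahler-Ricci soliton.
\end{enumerate}
\end{cor}

We are not aware of an earlier proof of any of these statements. They all follow from the next theorem, which is geometric. In it, $\beta(v)=A_{X,\D}(v)-S(\xi;v)$, and $\|v\|$ is a norm that vanishes exactly on the valuations coming from the torus (Section \ref{ss:norm}). A \emph{certificate} is a finite set of lattice points with rational weights, such that every divisor in an associated finite type family is log canonical (Definition \ref{def:cert}).

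\begin{thm}[Finite criterion]\label{thm:finite}
Let $(X,\D)\to Z\ni o$ be a log Fano fibration germ with an effective good action of a torus $\T$, and let $\xi$ be the soliton candidate. The following are equivalent.
\begin{enumerate}
\item[(a)] $(X,\D,\xi)$ is $\T$-equivariantly K-polystable, and $\T$ is a maximal torus acting on the germ.
\item[(b)] There is $\gamma>0$ such that $\beta(v)\ge\gamma\|v\|$ for all $\T$-invariant $v\in\Val^*_{X,o}$.
\item[(c)] $(X,\D,\T)$ admits a certificate.
\end{enumerate}
\end{thm}

Condition (b) is a form of reduced uniform stability. For log Fano pairs, its equivalence with K-polystability is due to \cite{XZ20,LXZ22,BLXZ23}. The new point is (c).

\medskip
\noindent{\bf Outline of the proof}

{\it Uniform stability.} We add a small multiple of a divisor of $\T$-weight zero to $\D$, and apply \cite{HMQWZ26} to the new pair. Weighted volumes are discrete by a theorem of Fan and Wang \cite{FW26}, so the resulting degeneration is still K-semistable for the original pair. Polystability forces it to be trivial, and this gives (b). The idea of perturbing the boundary and using a gap also appears in \cite{LXZ22,Zho23}.

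{\it Certificates.} Our divisors are variants of the basis type divisors of Fujita and Odaka \cite{FO18}. The usual approximation of $S$ by such divisors \cite{BJ20} has an error proportional to $A_{X,\D}(v)$. This is too coarse here, because $\beta$ vanishes on all valuations coming from $\T$. We use only sections whose exponents are interior points of an Okounkov body. A lifting lemma shows that each such exponent is attained by a section which vanishes as much as the concave transform predicts, with no error term. Jensen's inequality then shows that a certificate implies (b).

{\it The algorithms.} We enumerate chains of degenerations together with certificates for their last terms. Each chain gives an upper and a lower bound for $\W(X,\D)$. By \cite{HMQWZ26} and Theorem \ref{thm:finite}, the two bounds agree for some chain.

\medskip
Section \ref{s:prelim} recalls the results that we use. Section \ref{s:ok} contains the lifting lemma and the estimates for concave transforms. We prove Theorem \ref{thm:finite} in Section \ref{s:cert}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} in Section \ref{s:alg}.

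\section{Preliminaries}\label{s:prelim}

\subsection{Log Fano fibration germs}
We follow the terminology of \cite{HMQWZ26}. A log Fano fibration germ consists of a klt pair $(X,\D)$ with rational boundary, a projective contraction $X\to Z$ to an affine variety such that $L=-(K_X+\D)$ is ample, and a closed point $o\in Z$. Put $n=\dim X$. Fix $l_0$ such that $l_0L$ is very ample and Cartier, and let
\[
R=\bigoplus_{m\in l_0\N}R_m,\qquad R_m=H^0(X,mL).
\]
Let $\Val^*_{X,o}$ be the set of valuations $v$ centered over $o$ with $A(v):=A_{X,\D}(v)<\infty$. The weighted volume is
\[
\W(v)=\int_0^\infty e^{A(v)-x}\DHm_v(dx),\qquad \W(X,\D)=\inf_v\W(v),
\]
where $\DHm_v$ is the derivative in $x$ of $\lim_m n!\,m^{-n}\dim (R_m/\{s\mid v(s)\ge mx\})$. A quasi-monomial valuation $v$ is \emph{special} if $\Gr_vR$ is finitely generated and the induced degeneration $(X_v,\D_v)$ is klt.

\begin{thm}[\cite{HMQWZ26}]\label{thm:HMQWZ}
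\begin{enumerate}
\item $\W$ has a unique minimizer $v_0$. It is special and invariant under every algebraic group acting on the germ. The induced polarized germ $(X_{v_0},\D_{v_0},\xi_0)$ is K-semistable and has weighted volume $\W(X,\D)$.
\item The infimum defining $\W(X,\D)$ can be taken over valuations with $A(v)\le n$.
\item The weighted volume is lower semicontinuous in $\Q$-Gorenstein families.
\end{enumerate}
\end{thm}

Part (1) is Theorem 1.1 with Remark 4.28 and Corollaries 5.17 and 6.21 there. Part (2) follows from Theorem 5.7 and Proposition 5.8, and (3) is Corollary 5.18. We also need the following result, which extends \cite{XZ24}.

\begin{thm}[{\cite[Corollary 1.2]{FW26}}]\label{thm:FW}
Fix $n$ and a finite set $I\subset[0,1]\cap\Q$. The weighted volumes of $n$-dimensional log Fano fibration germs with coefficients in $I$ form a set that is discrete away from zero.
\end{thm}

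\subsection{Torus actions}\label{ss:torus}
Let a torus $\T$ act effectively on the germ, and assume that the action is good: every orbit closure meets the fiber over $o$. Let $M$ and $N$ be its weight and coweight lattices. The canonical linearization gives a decomposition $R_m=\bigoplus_{\alpha\in M}R_{m,\alpha}$ into finite dimensional spaces. We call the elements of these spaces \emph{homogeneous}. Write $\Val^\T$ for the set of $\T$-invariant elements of $\Val^*_{X,o}$. For $0\neq s\in R_m$ we put
\[
v^\circ(s)=v(s)-mA(v).
\]
A vector $\eta$ in the Reeb cone defines a valuation $\wt_\eta$ with $\wt_\eta^\circ(s)=\la\alpha,\eta\ra$ on $R_{m,\alpha}$. We call these valuations \emph{toric}. More generally, the twist $v_\eta$ of a $\T$-invariant valuation $v$ on $X$ is centered over $o$, and
\begin{equation}\label{eq:twist}
v_\eta^\circ(s)=v^\circ(s)+\la\alpha,\eta\ra\qquad(s\in R_{m,\alpha}).
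\end{equation}
An element of $\Val^\T$ is toric if and only if it is trivial on $\T$-invariant rational functions. Izumi's inequality \cite{Li18} on the relative cone $\operatorname{Spec}R$ gives a constant $C$ such that
\begin{equation}\label{eq:izumi}
v(s)\le C\,A(v)\,(m+|\alpha|)\qquad(v\in\Val^*_{X,o},\ 0\ne s\in R_{m,\alpha}).
\end{equation}

The function $h(\eta)=\W(\wt_\eta)$ is strictly convex on the Reeb cone and has a unique critical point $\xi$, the \emph{soliton candidate} \cite[Example 6.10]{HMQWZ26}. For $v\in\Val^\T$, choose bases of the $R_{m,\alpha}$ compatible with $v$. Let $S(\xi;v)$ be the limit of the averages of $v(s)/m$ over these bases, taken with weights $e^{-\la\alpha,\xi\ra/m}$. Put $\beta(v)=A(v)-S(\xi;v)$. We use the following facts from \cite[Lemma 6.12, Theorem 6.13 and Lemma 6.16]{HMQWZ26}.
\begin{enumerate}
\item[(K1)] $(X,\D,\xi)$ is K-semistable if and only if $\beta\ge0$ on $\Val^\T$, if and only if $h(\xi)=\W(X,\D)$. In particular this does not depend on the torus.
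\item[(K2)] If $(X,\D,\xi)$ is K-semistable and $v\in\Val^\T$ is special, then $(X_v,\D_v,\xi)$ is K-semistable if and only if $\beta(v)=0$.
\end{enumerate}
A K-semistable germ is \emph{$\T$-equivariantly K-polystable} if every special divisorial $v\in\Val^\T$ with $\beta(v)=0$ induces a product test configuration.

\subsection{Degeneration data}
A special valuation may have irrational values, but it is described by a real vector and a finite amount of algebraic data.

\begin{defi}
A \emph{datum} of rank $r\geq0$ for $(X,\D)\to Z\ni o$ is a $\G_m^r$-equivariant $\Q$-Gorenstein family of log Fano fibration germs over $\A^r$, together with an identification of the fiber over $(1,\dots,1)$ with the given germ. We require that $\G_m^r$ acts effectively on the central fiber $(X',\D')$, that this action is good, and that $\R^r_{>0}$ lies in its Reeb cone. We write $X\rightsquigarrow X'$.
\end{defi}

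The Rees construction gives the following standard dictionary. See \cite[Lemmas 2.10 and 2.58]{LX18} and \cite{XZ25} for singularities, and \cite[Section 3.1 and Lemma 4.23]{HMQWZ26} for the passage to germs by the relative cone.
\begin{enumerate}
\item[(D1)] A datum and a vector $\eta\in\R^r_{>0}$ determine a special valuation $v(\eta)$ with degeneration $(X',\D')$, and $\W_{X,\D}(v(\eta))=\W_{X',\D'}(\wt_\eta)$.
\item[(D2)] Every special valuation is of this form. If it is $\T$-invariant, the datum can be chosen $\T$-equivariant.
\item[(D3)] We have $\W(X',\D')\le\W(X,\D)$. If the datum is $\T$-equivariant, then $X$ and $X'$ have the same function $h$ on the Reeb cone of $\T$.
\end{enumerate}
For a $\T$-equivariant datum, the torus $\T\cdot\G_m^r$ acting on $X'$ has the same rank as $\T$ if and only if $v(\eta)$ is toric. Indeed, $\Gr_{v(\eta)}R$ is graded by $(m,\alpha,v(\eta)^\circ)$, and the rank is unchanged exactly when the last entry is a linear function of the first two.

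\begin{lem}\label{lem:star}
Condition {\rm(a)} of Theorem \ref{thm:finite} holds if and only if $(X,\D,\xi)$ is K-semistable and
\begin{equation}\tag{$*$}
\text{every special $v\in\Val^\T$ such that $(X_v,\D_v,\xi)$ is K-semistable is toric.}
\end{equation}
\end{lem}

\begin{proof}
Assume (a), and let $v$ be as in $(*)$. Choose a $\T$-equivariant datum for $v$ and an integral $\eta\in\R^r_{>0}$. The divisorial valuation $v(\eta)$ has the same degeneration as $v$. So $\beta(v(\eta))=0$ by (K2), and $X_v\cong X$ equivariantly. As $\T$ is maximal, $\T\cdot\G_m^r$ has the same rank as $\T$. Hence $v$ is toric.

Conversely, $(*)$ and (K2) give equivariant K-polystability. If a larger torus acted, a Reeb vector of it outside $N_\R$ would violate $(*)$.
\end{proof}

\subsection{Effective procedures}\label{ss:eff}
We use Gr\"obner bases, algorithmic resolution of singularities \cite{BM97}, and Tarski's decision procedure for real closed fields. They have the following standard consequences.

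\begin{enumerate}
\item[(E1)] It is decidable whether all members of a given finite type family of pairs are log canonical. Take a log resolution of the total space. By generic smoothness it is a fiberwise log resolution over an explicit dense open subset of the base. Read off the discrepancies there, and repeat on the complement.

\item[(E2)] The data for a given germ can be enumerated, also equivariantly, and so can the tori acting on it. Each defining property is either decidable from a presentation, or witnessed by a further finite object such as a Cartier multiple or an embedding.

\item[(E3)] The function $h$ is computable from the multigraded Hilbert series of $R$. It is the Laplace transform of a piecewise polynomial measure with rational data. Hence it has the form $\sum_jq_j(\eta)e^{-\la p_j,\eta\ra}$, with $p_j\in M_\Q$ and $q_j$ rational functions over $\Q$. By strict convexity, $\xi$ and $h(\xi)$ are computable to any precision.

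\item[(E4)] Suppose $X=Z$. Then $h(\eta)=n!\,e^{A(\wt_\eta)}\vol(\wt_\eta)$, where $A(\wt_\eta)$ is linear in $\eta$ and $\vol(\wt_\eta)$ is a rational function, homogeneous of degree $-n$. So $\xi$ minimizes $\vol(\wt_\eta)$ on the hyperplane $A(\wt_\eta)=n$. Its coordinates are algebraic numbers, which can be computed exactly.

\item[(E5)] A maximal torus containing a given good torus $\T$ can be computed. The automorphisms commuting with $\T$ form a linear algebraic group, which acts faithfully on finitely many weight spaces of $R$. Its rank is computable from its Lie algebra.
\end{enumerate}

\section{Okounkov bodies and lifting of sections}\label{s:ok}

In this section and the next, $\T$ and $\xi$ are as in Theorem \ref{thm:finite}.

\subsection{An Okounkov body centered at the canonical point}
Take a $\T$-equivariant resolution of $X$ and a $\T$-fixed point on it over $o$. Choose regular parameters $z_1,\dots,z_n$ at this point which are $\T$-eigenfunctions. Let $w$ be the monomial valuation that gives them fixed positive algebraic weights, linearly independent over $\Q$. We identify the value group of $w$ with $\Z^n$, and define
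\[
\nu(s)=w^\circ(s)\in\Z^n\qquad(0\ne s\in R_m).
\]
Concretely, write $s=g\cdot(d\log z_1\wedge\dots\wedge d\log z_n)^{-m}$. Then $\nu(s)$ is the leading exponent of $g$. So $\nu$ is computable and has one-dimensional leaves. The logarithmic form is $\T$-invariant, so there is a surjective linear map $\chi:\R^n\to M_\R$, defined over $\Z$, with $\chi(\nu(s))=\alpha$ for $s\in R_{m,\alpha}$.

Let $\bO\subset\R^n$ be the closure of the set of points $\nu(s)/m$, for $m>0$ and $s\in R_m$ homogeneous. It is convex with nonempty interior. The map $\chi|_{\bO}$ is proper, and its image is the moment polyhedron.

For $v\in\Val^\T$ and $t\in\R$, let $\bO^t$ be the closure of the set of those points $\nu(s)/m$ with $v^\circ(s)\ge mt$. The concave transform
\[
\varphi_v(y)=\sup\{t\mid y\in\bO^t\}
\]
is concave on $\bO$ and continuous on $\inte\bO$. It is finite by \eqref{eq:izumi}. By definition,
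\begin{equation}\label{eq:upper}
v^\circ(s)\le m\,\varphi_v(\nu(s)/m).
\end{equation}
Let $s$ run through bases of the spaces $R_{m,\alpha}$ compatible with $v$. Then
\begin{equation}\label{eq:BC}
m^{-n}\sum_s\delta_{(\alpha/m,\;v^\circ(s)/m)}\longrightarrow(\chi,\varphi_v)_*(dy|_\bO)
\end{equation}
against compactly supported test functions. This is the theorem of Boucksom and Chen \cite{BC11}, applied to the subalgebras $\bigoplus_{\la\alpha,\xi\ra\le cm}R_{m,\alpha}$; compare \cite[Section 4]{HMQWZ26}. Thus
\[
d\mu=\rho(y)\,dy,\qquad \rho(y)=\frac{n!}{h(\xi)}\,e^{-\la\chi(y),\xi\ra},
\]
is a probability measure on $\bO$, and
\begin{equation}\label{eq:beta}
\beta(v)=-\int\varphi_v\,d\mu,\qquad\int\chi\,d\mu=0.
\end{equation}
The second equality says that $\xi$ is a critical point of $h$. It implies that $\ker\chi$ meets $\inte\bO$.

\subsection{The lifting lemma}
The next lemma is a converse to \eqref{eq:upper}. Multiplier ideals were used in a similar way for uniform Fujita approximation in \cite[Section 5]{BJ20}. What matters here is that the estimate has no error term.

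\begin{lem}\label{lem:lift}
Let $v\in\Val^\T$, $0<m\in l_0\N$ and $u\in\Z^n$. Suppose that $p=u/(m+1)$ lies in $\inte\bO$. Then there is a homogeneous $s\in R_m$ such that
\[
\nu(s)=u,\qquad v^\circ(s)\ge(m+1)\,\varphi_v(p).
\]
\end{lem}

\begin{proof}
Fix $t<\varphi_v(p)$. Then $p\in\inte\bO^t$. So there are finitely many $s_i\in R_{d_i}$ with $v^\circ(s_i)\ge td_i$ such that $p$ is an interior point of the convex hull of the $\nu(s_i)/d_i$.

Choose a log resolution $\pi:Y\to X$ dominating the model used to define $w$, and write $K_Y+B=\pi^*(K_X+\D)$. We may assume that $\pi^*L\sim_\Q H+N_0$ with $H$ ample and $N_0\ge0$. We may also assume that $B$, $N_0$, the $\pi^*\dv(s_i)$ and the $\dv(z_j)$ are supported on one simple normal crossing divisor. Since $w$ has rational rank $n$, its center on $Y$ is a point $q$ lying on $n$ components $E_1,\dots,E_n$ of this divisor. The values of their local equations form a basis of the value group, and we use this basis as coordinates on $\Z^n$.

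Put $E=\sum E_j$ and $a_j=A(E_j)$. Then $\ord_{E_j}B=1-a_j$ and $ma_j\in\Z$. If the divisor of a section $s\in R_d$ equals $\sum n_jE_j$ near $q$, then $\nu(s)=(n_j-da_j)_j$. Every $y\in\bO$ satisfies $y_j+a_j\ge0$, so $p_j+a_j>0$.

Let $\vep>0$ be small and rational. Since $p$ is an interior point of the convex hull, there are rational $\theta_i\ge0$ with $\sum\theta_i=1$ such that
\[
N=(m+1)\Big(\vep N_0+(1-\vep)\sum_i\frac{\theta_i}{d_i}\pi^*\dv(s_i)\Big)
\]
has coefficient $u_j+(m+1)a_j$ along each $E_j$. The coefficient of $N+B$ along $E_j$ is then the integer $u_j+ma_j+1$. So $(Y,E+\{N+B\})$ is a log smooth lc pair, and $q$ is an lc center of it. Consider the Cartier divisor $P=\pi^*(mL)-\lfloor N+B\rfloor+E$. The class
\[
P-(K_Y+E+\{N+B\})\sim_\Q(m+1)\pi^*L-N\sim_\Q(m+1)\vep H
\]
is ample. By the vanishing theorem for lc centers \cite[Theorem 8.1]{Fuj11}, $P$ has a section that does not vanish at $q$. This is a rational section $s$ of $\pi^*(mL)$ with
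\[
\dv(s)\ge\lfloor N+B\rfloor-E,\quad\text{with equality near }q.
\]
The right side is nonnegative along every nonexceptional prime divisor, because there $B\ge0$, and because $N$ has positive coefficient along each $E_j$. Hence $s\in R_m$, and $\nu(s)=u$.

Since $(Y,E+\{N+B\})$ is lc, we have $v(E+\{N+B\})\le A_Y(v)=A(v)+v(B)$. Therefore
\[
v(s)\ge v(N)+v(B)-v(E+\{N+B\})\ge v(N)-A(v).
\]
Also $v(N)\ge(m+1)(1-\vep)(t+A(v))$. Together these give
\[
v^\circ(s)\ge(m+1)\big((1-\vep)t-\vep A(v)\big).
\]
Both $v$ and $w$ are $\T$-invariant, so we may replace $s$ by its component of weight $\chi(u)$. The valuation $v$ takes finitely many values on $R_{m,\chi(u)}$. Let $\vep\to0$ and $t\to\varphi_v(p)$.
\end{proof}

\subsection{The reduced norm}\label{ss:norm}
For $v\in\Val^\T$ define
\[
\tau(v)=\sup_{\bO\cap\ker\chi}\varphi_v,\qquad\|v\|=\tau(v)+\beta(v).
\]
By concavity the supremum can be taken over interior points. So \eqref{eq:upper} and Lemma \ref{lem:lift} give
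\begin{equation}\label{eq:tau}
\tau(v)=\sup\{v^\circ(s)/m\mid m>0,\ 0\ne s\in R_{m,0}\}.
\end{equation}
The function $\alpha\mapsto\sup_{\bO\cap\chi^{-1}(\alpha)}\varphi_v$ is concave, and $0$ is an interior point of its domain. Let $\eta_v$ be a supergradient at $0$, and put
\[
\psi_v=\tau(v)+\la\chi,\eta_v\ra-\varphi_v .
\]
This function is convex and nonnegative on $\bO$. By \eqref{eq:beta},
\begin{equation}\label{eq:psi}
\int\psi_v\,d\mu=\|v\|.
\end{equation}

A general nonnegative convex function can have all its mass near $\partial\bO$. This does not happen for $\psi_v$.

\begin{lem}\label{lem:growth}
There is a constant $C$ such that $\psi_v(y)\le C(1+|y|)\|v\|$ for all $v\in\Val^\T$ and $y\in\inte\bO$. If $\|v\|=0$, then $v$ is toric.
\end{lem}

\begin{proof}
All constants below are independent of $v$. For $0\ne s\in R_{m,\alpha}$ put
\[
e(s)=m\tau(v)+\la\alpha,\eta_v\ra-v^\circ(s).
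\]
This is additive on products. For $m>0$, \eqref{eq:upper} gives $e(s)\ge m\psi_v(\nu(s)/m)\ge0$.

Fix nonconstant homogeneous generators $g_i$ of the $k$-algebra $R$, and a homogeneous $g_0$ of positive degree. Put $\Lambda=\max_ie(g_ig_0)$, so that $e(g_i)\le\Lambda$. For $b\gg0$, the linear form $bm+\la\alpha,\xi\ra$ is positive on all the $g_i$. So $R_{m,\alpha}$ is spanned by monomials of length at most $C_1(m+|\alpha|)$, and
\begin{equation}\label{eq:e}
e(s)\le C_1\Lambda\,(m+|\alpha|)\qquad(0\neq s\in R_{m,\alpha}).
\end{equation}
By density and continuity, $\psi_v(y)\le C_1\Lambda(1+|\chi(y)|)$ on $\inte\bO$.

It remains to show that $\Lambda\le C_2\|v\|$. Let $\sigma=g_ig_0\in R_{d,\delta}$ attain the maximum, and let $m=jd$. Every nonzero element of $\sigma^jR_{m,\alpha}\subset R_{2m,\alpha+j\delta}$ has $e\ge j\Lambda$. Hence a basis of $R_{2m,\alpha+j\delta}$ compatible with $v$ has at least $\dim R_{m,\alpha}$ members with $e/(2m)\ge\Lambda/(2d)$.

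Fix a closed ball $K$ in the interior of the moment polyhedron, sum over $\alpha\in mK$, and apply \eqref{eq:BC}. With $K'=\frac12(K+\delta/d)$ we obtain
\[
\int_{\bO\cap\chi^{-1}(K')}\psi_v\,dy\ \ge\ \frac{\Lambda}{2^{n+1}d}\,\vol(\bO\cap\chi^{-1}(K)).
\]
There are finitely many choices of $\sigma$, and $\rho$ is bounded below on $\chi^{-1}(K')$. So $\Lambda\le C_2\|v\|$ by \eqref{eq:psi}.

If $\|v\|=0$, then $e(s)=0$ for all homogeneous $s$ of positive degree, by \eqref{eq:e}. Thus $v$ is trivial on $\T$-invariant rational functions.
\end{proof}

The convergence in \eqref{eq:tau} is effective and uniform in $v$.

\begin{lem}\label{lem:m0}
One can compute $m_0$ with the following property. For all $m\in l_0\N$ with $m\ge m_0$ and all $v\in\Val^\T$, there is $0\neq s\in R_{m,0}$ with
\[
v^\circ(s)\ge(m+1)\big(\tau(v)-\tfrac12\|v\|\big).
\]
\end{lem}

\begin{proof}
By enumerating sections, we find a rational point $y_0\in\ker\chi$ and a rational $r>0$ such that the cube $y_0+[-2r,2r]^n$ lies in the interior of the convex hull of finitely many points $\nu(s)/m$. Compute a rational $\kappa\in(0,1]$ with $(2r)^n\rho\ge\kappa$ on this cube. A convex function is at most its average over any cube centered at the given point. So \eqref{eq:psi} gives $\psi_v\le\|v\|/\kappa$ on $K=y_0+[-r,r]^n$.

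By the definition of $\tau(v)$, there is $y_1\in\inte\bO\cap\ker\chi$ with $\psi_v(y_1)\le\|v\|/4$. (If $\|v\|=0$, then $\psi_v=0$ on $\inte\bO$.) Put $\theta=\kappa/4$. By convexity, $\psi_v\le\|v\|/2$ on the cube $(1-\theta)y_1+\theta K$. This cube lies in $\inte\bO$, is centered on $\ker\chi$, and has side $2\theta r$. Hence it contains a point $u/(m+1)$ with $u\in\Z^n\cap\ker\chi$ as soon as $m$ exceeds a bound computable from $\theta r$ and $\chi$. At this point $\varphi_v=\tau(v)-\psi_v$. Now apply Lemma \ref{lem:lift}.
\end{proof}

\section{Uniform stability and certificates}\label{s:cert}

\subsection{Uniform stability}

\begin{prop}\label{prop:ab}
Conditions {\rm(a)} and {\rm(b)} of Theorem \ref{thm:finite} are equivalent.
\end{prop}

\begin{proof}
Assume (b). The germ is K-semistable by (K1). A valuation as in $(*)$ has $\beta(v)=0$ by (K2), so it is toric by Lemma \ref{lem:growth}. Thus (a) holds by Lemma \ref{lem:star}.

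Now assume (a). Let $0\neq s\in R_{m,0}$ with $m>0$. Put $D=\frac1m\dv(s)$ and $\D_\vep=\D+\vep D$, where $\vep>0$ is small and rational. All constants below are independent of $m$ and $s$. By \eqref{eq:izumi}, $u(D)\le CA(u)$ for all $u\in\Val^*_{X,o}$. So for $\vep<1/(2C+2)$ the pair $(X,\D_\vep)$ is a log Fano fibration germ, with anticanonical class $(1-\vep)L$. The definition of the weighted volume gives
\begin{equation}\label{eq:pert}
\W_{X,\D_\vep}\Big(\frac u{1-\vep}\Big)=(1-\vep)^n\exp\Big(\frac{\vep\,(A(u)-u(D))}{1-\vep}\Big)\,\W_{X,\D}(u).
\end{equation}
By Theorem \ref{thm:HMQWZ}(2), it suffices to minimize the left side over those $u$ with $A(u)-\vep u(D)\le n$. These satisfy $A(u)\le2n$. Hence
\[
\W(X,\D_\vep)\ge(1-C_1\vep)\,\W(X,\D).
\]

Let $v_\vep$ be the minimizer for $(X,\D_\vep)$. It is $\T$-invariant and special. Choose a $\T$-equivariant datum for it, with central fiber $(X',\D'+\vep D')$. The closure of $D$ in the family is $\Q$-Cartier. Indeed, $s$ extends to a rational section of a multiple of the anticanonical class of the family, and its divisor differs from $m$ times that closure by pullbacks of coordinate hyperplanes. So the same family is a datum for $(X,\D)$, with central fiber $(X',\D')$.

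Apply \eqref{eq:pert} on $X'$ to valuations with $A_{X',\D'}(u)\le n$. Since $u(D')\ge0$, we get
\[
\W(X,\D_\vep)=\W(X',\D'+\vep D')\le e^{n\vep/(1-\vep)}\,\W(X',\D').
\]
Together with (D3), this yields
\[
(1-C_2\vep)\,\W(X,\D)\le\W(X',\D')\le\W(X,\D).
\]
If $l\D$ is integral, then so is $l\D'$. By Theorem \ref{thm:FW}, we can therefore fix $\vep$, independently of $s$, such that $\W(X',\D')=\W(X,\D)=h(\xi)$. Then $(X',\D',\xi)$ is K-semistable by (D3) and (K1). So $v_\vep$ is toric by Lemma \ref{lem:star}.

Since $s$ has weight zero, $\wt_\eta(D)=A(\wt_\eta)$ for all $\eta$. By \eqref{eq:pert}, the soliton candidate of $(X,\D_\vep)$ is $\xi/(1-\vep)$. The minimizer is toric, so $(X,\D_\vep,\xi/(1-\vep))$ is K-semistable. By (K1), this means that
\[
A(v)-\vep\,v(D)\ge(1-\vep)\,S(\xi;v)\qquad(v\in\Val^\T).
\]
Equivalently, $\beta(v)\ge\vep\,\big(v^\circ(s)/m+\beta(v)\big)$. Taking the supremum over $s$ and using \eqref{eq:tau}, we obtain $\beta(v)\ge\vep\|v\|$.
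\end{proof}

\subsection{Certificates}
For $u\in\Z^n$ and a given $m$, let $p_u=u/(m+1)$. Let $Q_u$ be the cube with center $p_u$ and side $1/(m+1)$.

\begin{defi}\label{def:cert}
A \emph{certificate} for $(X,\D,\T)$ consists of an integer $m\in l_0\N$ with $m\ge m_0$, a rational number $\vep\in(0,1)$, a finite set $U\subset\Z^n$, and positive rational numbers $(c_u)_{u\in U}$, subject to the following conditions.
\begin{enumerate}
\item[(C1)] $\sum c_u=1$ and $\sum c_u\chi(u)=0$.
\item[(C2)] For each $u\in U$, we have $Q_u\subset\inte\bO$ and $c_u<(1+\vep/4)\vol(Q_u)\min_{Q_u}\rho$.
\item[(C3)] For all nonzero $s\in R_{m,0}$ and all homogeneous $s_u\in R_m$ with $\nu(s_u)=u$, the pair $(X,\D+G)$ is log canonical, where
\[
G=\frac{\vep}{m}\dv(s)+\frac{1-\vep}{m}\sum_{u\in U}c_u\dv(s_u).
\]
\end{enumerate}
\end{defi}

The divisors in (C3) form a family of finite type, so (C3) is decidable by (E1). The inclusions in (C2), when true, are witnessed by finitely many sections. The inequalities in (C2) are strict inequalities between computable real numbers, by (E3). Hence \emph{if a certificate exists, an exhaustive search finds one and verifies it}.

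For $G$ as in (C3) and any valuation $v$, we have
\begin{equation}\label{eq:G}
m\big(v(G)-A(v)\big)=\vep\,v^\circ(s)+(1-\vep)\sum_uc_u\,v^\circ(s_u).
\end{equation}

\begin{prop}\label{prop:cb}
If a certificate exists, then $\beta(v)\ge\frac\vep4\|v\|$ for all $v\in\Val^\T$.
\end{prop}

\begin{proof}
The cubes $Q_u$ have disjoint interiors, and $\psi_v$ is convex and nonnegative. Jensen's inequality and (C2) give
\[
\sum_uc_u\psi_v(p_u)\le(1+\vep/4)\sum_u\int_{Q_u}\psi_v\,d\mu\le(1+\vep/4)\|v\|.
\]
By (C1), it follows that
\[
\sum_uc_u\varphi_v(p_u)=\tau(v)-\sum_uc_u\psi_v(p_u)\ge-\beta(v)-\tfrac\vep4\|v\|.
\]
Choose the $s_u$ by Lemma \ref{lem:lift} and $s$ by Lemma \ref{lem:m0}. The expression \eqref{eq:G} is nonpositive by (C3). Dividing by $m+1$, we find
\[
0\ge\vep\big(-\beta(v)+\tfrac12\|v\|\big)+(1-\vep)\big(-\beta(v)-\tfrac\vep4\|v\|\big)\ge-\beta(v)+\tfrac\vep4\|v\|.\qedhere
\]
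\end{proof}

\begin{prop}\label{prop:bc}
If $\beta\ge\gamma\|\cdot\|$ on $\Val^\T$ for some $\gamma\in(0,1)$, then a certificate exists.
\end{prop}

\begin{proof}
Fix a rational $\vep\in(0,\gamma/2]$. We first construct data satisfying (C1), (C2) and
\begin{equation}\label{eq:quad}
\sum_uc_u\,\psi_v(u/m)\ge(1-\gamma/2)\|v\|\qquad(v\in\Val^\T).
\end{equation}

Let $K\subset\inte\bO$ be a large compact convex set. For $m\gg0$, let $U$ be the set of $u$ such that $Q_u$ meets $K$, and put $c'_u=\mu(Q_u)$. By Lemma \ref{lem:growth},
\[
\int_{\bO\setminus K}\psi_v\,d\mu\le C\|v\|\int_{\bO\setminus K}(1+|y|)\,d\mu,
\]
and the last integral tends to zero as $K$ increases. The same lemma and convexity show that $\psi_v$ is $C_K\|v\|$-Lipschitz on a fixed neighborhood of $K$. Hence $\sum c'_u\psi_v(u/m)\ge(1-\gamma/4)\|v\|$ for all $v$, provided that first $K$ and then $m$ are large enough.

As $K$ increases and $m\to\infty$, we have $\sum c'_u\to1$ and $\sum c'_u\chi(p_u)\to0$, by \eqref{eq:beta}. Fix a ball $K_0$ with closure in $\inte\bO$, and consider the weights
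\[
c_u=c'_u\Big(1+\mathbf 1_{K_0}(p_u)\big(a+\la\chi(p_u),b\ra\big)\Big),\qquad(a,b)\in\R\times N_\R .
\]
Condition (C1) is a linear system for $(a,b)$. Its matrix converges to the matrix of second moments of $(1,\chi)$ on $K_0$, which is positive definite. So it has a solution tending to zero, and $c_u/c'_u\to1$ uniformly in $u$. The ratio $\max_{Q_u}\rho/\min_{Q_u}\rho$ also tends to $1$ uniformly. Thus (C2) and \eqref{eq:quad} hold for large $K$ and $m$, with room to spare. The equations in (C1) are rational, so we may take the $c_u$ rational.

We now check (C3). Let $v\in\Val^\T$. By \eqref{eq:tau}, $v^\circ(s)/m\le\tau(v)=-\beta(v)+\|v\|$. By \eqref{eq:upper}, (C1) and \eqref{eq:quad},
\[
\frac1m\sum_uc_uv^\circ(s_u)\le\tau(v)-\sum_uc_u\psi_v(u/m)\le-\beta(v)+\frac\gamma2\|v\|.
\]
So \eqref{eq:G} gives
\[
v(G)-A(v)\le-\beta(v)+(\vep+\gamma/2)\|v\|\le0.
\]
The divisor $G$ is $\T$-invariant. If $(X,\D+G)$ were not lc, some $\T$-invariant divisorial valuation $v$ on $X$ would make \eqref{eq:G} positive. By \eqref{eq:twist} and (C1), twisting $v$ by $\xi$ does not change \eqref{eq:G}. The twisted valuation lies in $\Val^\T$, which is a contradiction.
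\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Combine Propositions \ref{prop:ab}, \ref{prop:cb} and \ref{prop:bc}.
\end{proof}

\section{The algorithms}\label{s:alg}

\subsection{Certified chains}
A \emph{chain} is a sequence of data
\[
X\rightsquigarrow X_1\rightsquigarrow\dots\rightsquigarrow X_l
\]
together with tori $\T_1\subset\dots\subset\T_l$. Here $\T_i$ acts effectively on $(X_i,\D_i)$ and contains the torus of the $i$-th datum, and the next datum is $\T_i$-equivariant. The chain is \emph{certified} if it comes with a certificate for $(X_l,\D_l,\T_l)$. We write $h_l$ and $\xi_l$ for the function $h$ and the soliton candidate of $(X_l,\D_l,\T_l)$. Let $\sigma\subset N(\T_l)_\R$ be the image of the orthant $\R^r_{>0}$ of the first datum.

Certified chains can be enumerated, by (E2) and the remarks after Definition \ref{def:cert}.

\begin{prop}\label{prop:chain}
Every certified chain satisfies
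\begin{equation}\label{eq:sandwich}
h_l(\xi_l)\le\W(X,\D)\le\W(v(\eta))=h_l(\eta)\qquad(\eta\in\sigma).
\end{equation}
If $\xi_l\in\sigma$, then $v_0=v(\xi_l)$, the germ $(X_1,\D_1,\xi_l)$ is its K-semistable degeneration, and $(X_l,\D_l,\xi_l)$ is K-polystable. Moreover, a certified chain with $\xi_l\in\sigma$ exists.
\end{prop}

\begin{proof}
By Theorem \ref{thm:finite}, $(X_l,\D_l,\xi_l)$ is K-polystable. So $h_l(\xi_l)=\W(X_l,\D_l)$ by (K1), and \eqref{eq:sandwich} follows from (D1) and (D3). If $\xi_l\in\sigma$, then $v(\xi_l)$ minimizes $\W$. It equals $v_0$ by Theorem \ref{thm:HMQWZ}(1).

For existence, choose a first datum with $v_0=v(\xi_0)$, using (D2). Then $(X_1,\D_1,\xi_0)$ is K-semistable. Among the chains that begin with this datum and for which $(X_l,\D_l,\xi_0)$ is K-semistable, choose one with $\T_l$ of maximal rank. This is possible because the rank is at most $n$. By (K1), $\xi_l=\xi_0\in\sigma$. A valuation violating $(*)$ on $X_l$ would extend the chain and increase the rank. So $(X_l,\D_l,\T_l)$ has a certificate, by Lemma \ref{lem:star} and Theorem \ref{thm:finite}.
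\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Enumerate certified chains together with rational vectors $\eta\in\sigma$. Evaluate both ends of \eqref{eq:sandwich} with increasing precision, using (E3). Stop when the two bounds are within the prescribed distance. This happens by Proposition \ref{prop:chain} and the continuity of $h_l$.

(3) Enumerate certified chains, and ask whether $\xi_l\in\sigma$, that is, whether $h_l$ has a critical point in $\sigma$. By (E3), this is a first order sentence about $(\R,+,\cdot,\exp)$. Stop at the first positive answer and output the chain. By Proposition \ref{prop:chain}, the search stops and the output is correct.

(2) Regard the singularity as a germ with $X=Z$, and shrink $X$ so that $l_0L$ is trivial. Then $R$ is a polynomial ring in one variable over $R_0$. The same holds for every degeneration in a chain, so each $X_i$ is a log Fano cone. For $a>0$ we have $\W(av)=n!\,e^{aA(v)}a^{-n}\vol(v)$. Hence $v_0$ is the minimizer of the normalized volume, scaled so that $A(v_0)=n$. By (E4), $\xi_l$ is an exactly computable algebraic vector, so the test $\xi_l\in\sigma$ needs no oracle. Run the algorithm of (3). The local volume is the algebraic number $n^n\vol(\wt_{\xi_l})$.
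\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) For a log Fano pair, take $Z$ to be a point and $\xi=0$. For a cone, take $X=Z$ and scale the Reeb vector $\xi$ so that $A(\wt_\xi)=n$. By (E5), we may assume that $\T$ is maximal. We can test whether $\xi$ is the soliton candidate. For a pair this is the vanishing of a rational barycenter, and for a cone we use (E4). If it is not, the object is K-unstable by (K1). So assume that it is.

To decide K-semistability, run two searches in parallel. The first looks for a datum and a rational $\eta$ with $\W(v(\eta))<h(\xi)$. It succeeds exactly when the object is K-unstable, by Theorem \ref{thm:HMQWZ}(1), (D2) and continuity. The second looks for a $\T$-equivariant certified chain with $\T\subset\T_1$ and $\xi_l=\xi$. This equality is decidable as above. Such a chain gives $\W(X,\D)\ge h_l(\xi)=h(\xi)$, hence K-semistability. Conversely, if the object is K-semistable, the maximal rank argument of Proposition \ref{prop:chain} produces such a chain. So exactly one search succeeds.

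To decide K-polystability, run two further searches. The first looks for a certificate for $(X,\D,\T)$. The second looks for a $\T$-equivariant datum of rank one whose valuation $v$ is not toric and has $\beta(v)\le0$. Being toric is decided by the rank of the torus on the central fiber. The number $\beta(v)$ is the derivative of $\log h$ on the central fiber, at $\xi$ and in the direction of the new $\G_m$-action. It is an explicit algebraic number, so its sign is decidable. Exactly one search succeeds, by Theorem \ref{thm:finite}, Lemma \ref{lem:growth} and the definition of K-polystability. The statements about metrics follow from \cite{CDS15,Tia15,Li22,LXZ22} and \cite{CS19,Li21}.

(2) Let $B$ be an irreducible component of the base, and apply (1) over the algebraic closure of $k(B)$. The successful searches return finite objects, which are defined over a generically finite cover of $B$. Their verification consists of finitely many Gr\"obner basis computations, linear algebra and log resolutions, and of real inequalities that depend only on Hilbert series. Each of these remains valid at all points of an explicit dense open subset of the cover. So we know the answer on an explicit dense open subset of $B$. Repeat on its complement.

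(3) Let $\T$ be a maximal torus of automorphisms and $\xi$ its soliton candidate. By \cite{HL23,BLXZ23}, a K\"ahler-Ricci soliton exists if and only if $(X,\xi)$ is $\T$-equivariantly K-polystable. Run the last two searches in the proof of (1). The condition $\beta(v)\le0$ is now a first order sentence about $(\R,+,\cdot,\exp)$, and it is decidable under Schanuel's conjecture by \cite{MW96}.
\end{proof}

\end{document}
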